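\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Sw}{\operatorname{Sw}}

\title{On injective maps and acyclic curves of the affine plane in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over an algebraically closed field of characteristic $p>0$, every injective polynomial map of the plane to itself is a composite of automorphisms and copies of $(x,y)\mapsto(x^p,y)$. We then prove the Lin--Zaidenberg theorem in characteristic $p$: such a composite carries any acyclic plane curve, with arbitrary singularities and any number of components, to one of the normal forms known over $\mathbb C$. Using generalised Asanuma varieties, we show that the first theorem fails in every dimension $\geqslant 3$.
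\end{abstract}

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic $p>0$. The letter $q$ is reserved for powers of $p$, and $\ell$ for a prime different from $p$. If $R$ is a $k$-domain, then $R^q$ is its subring of $q$-th powers and $R^{[n]}$ is an $n$-variable polynomial algebra over it. The {\it partial Frobenius map} of $\A^n$ is
$$\Fr(x_1,x_2,\ldots,x_n)=(x_1^p,x_2,\ldots,x_n).$$

An injective polynomial map $\mathbb C^2\to\mathbb C^2$ is an automorphism, so by Jung's theorem \cite{jung} it is built from affine and triangular maps. Van der Kulk \cite{vdk} extended the description of automorphisms to all fields. In characteristic $p$, however, there are further injective maps, such as $\Fr$. They produce the non-trivial lines of Segre \cite{segre} and Nagata \cite{nag}. These lines give rise to Asanuma's fibrations \cite{asa}, to Gupta's counterexamples to the Zariski Cancellation Problem (\cite{inv}, \cite{adv}), and to the exotic members of the family studied by Ghosh and Gupta in \cite{gg}. One would like to know whether $\Fr$ accounts for the whole difference from characteristic zero.

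\medskip\noindent
{\bf Question 1.} Is every injective morphism $\A^n\to\A^n$ a composite of automorphisms and copies of $\Fr$?

\medskip
For $n=2$, Ganong \cite{sand} gave an affirmative answer for maps of degree $p$. Daigle \cite{dai} studied maps of arbitrary degree and related their structure to the existence of ``companions'' of weak variables. Any such map factors into steps of degree $p$ through normal surfaces, but there is no evident reason for these surfaces to be smooth or rational. In section 3 we prove (Theorem \ref{main}):

\medskip\noindent
{\bf Theorem A.} Every injective morphism $\A^2\to\A^2$ is a composite of automorphisms and copies of $\Fr$.

\medskip
This gives generators for the automorphism group of the perfect ring $k[x^{1/p^\infty},y^{1/p^\infty}]$ and describes its finite subgroups (Corollary \ref{perf}).

Over $\mathbb C$, Abhyankar and Moh \cite{am} and Suzuki \cite{suz} showed that a line in the plane can be straightened. Lin and Zaidenberg \cite{lz} went on to classify all contractible plane curves up to automorphisms. Call a reduced curve $L$ {\it acyclic} if it is connected and $H^1(L,\Ql)=0$.

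\medskip\noindent
{\bf Question 2.} What are the acyclic curves in $\A^2$ in characteristic $p$?

\medskip
The idea of allowing Frobenius maps as well as automorphisms comes from the conjecture on lines discussed in \cite{kod} and \cite{moh}, which concerns smooth irreducible curves. For singular curves, the closest result known to us is due to Daigle \cite{pen}: if almost all the curves $f=c$ are rational with one place at infinity, then $k[x,y]^q\subseteq k[f,h]$ for some $h$ and $q$. In section 4 we answer Question 2 in full (Theorem \ref{lz}):

\medskip\noindent
{\bf Theorem B.} A reduced curve $L\subset\A^2$ is acyclic if and only if some composite of automorphisms and copies of $\Fr$ maps it onto a curve of one of the following types:
\begin{enumerate}
\item[\rm(i)] $y\prod_i(x-\beta_i)=0$, where $\beta_i\in k$;
\item[\rm(ii)] $x^{\epsilon}y^{\epsilon'}\prod_i(x^a-\beta_iy^b)=0$, where $\epsilon,\epsilon'\in\{0,1\}$, $\beta_i\in k^*$, and $a,b$ are coprime positive integers not divisible by $p$.
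\end{enumerate}

In section 5 we use Gupta's theorem on generalised Asanuma varieties to settle the remaining cases of Question 1 (Theorem \ref{high}):

\medskip\noindent
{\bf Theorem C.} For every $n\geqslant3$ there is an injective morphism $\A^n\to\A^n$ of degree $p^2$ which is not a composite of automorphisms and copies of $\Fr$.

\medskip
Theorem A rests on a characteristic $p$ substitute for Rentschler's theorem \cite{ren} on locally nilpotent derivations (Proposition \ref{der}). The numbers $c_i$ and $\kappa_i$ in its proof are versions of the skewness and thinness of Favre and Jonsson \cite{fj}. For Theorem B, the plan of computing Euler characteristics in a pencil and proving that the pencil is isotrivial comes from the complex case (\cite{suz}, \cite{lz}). What has to be added is the control of wild ramification and of inseparable maps. The results that we quote are collected in section 2.

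\section{Preliminaries}

\noindent
{\bf Definition.} A {\it degree function} on a $k$-domain $B$ is a map $\delta:B\setminus\{0\}\to\mathbb Z$ such that $-\delta$ is a valuation trivial on $k$. We put $\delta(0)=-\infty$.

\medskip
Each component of an acyclic affine curve has normalisation $\A^1$. So a regular function on such a component is either constant or takes every value.

We shall recognise injective maps by the following lemma.

\begin{lem}\label{bij}
For $U,V\in k[x,y]$ and $\Phi=(U,V)$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\Phi$ is injective.
\item[\rm(ii)] $k(x,y)$ is purely inseparable over $k(U,V)$, and $\Phi$ contracts no curve.
\item[\rm(iii)] $k[x,y]^q\subseteq k[U,V]$ for some $q$.
\end{enumerate}
If they hold, then $\Phi$ is a universal homeomorphism.
\end{lem}

\begin{proof}
Only (ii)$\Rightarrow$(iii) needs an argument. Let $R$ be the integral closure of $k[U,V]$ in $k(x,y)$, so that $R^q\subseteq k[U,V]$ for some $q$. By Zariski's Main Theorem, $\A^2$ is an affine open subset of $\operatorname{Spec}R$. Its complement is empty or of pure codimension one. Since $\operatorname{Spec}R\to\operatorname{Spec}k[U,V]$ is bijective, in the second case some non-constant element of $k[U,V]$ would be a unit of $k[x,y]$. Hence $R=k[x,y]$.
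\end{proof}

The next statement is the Mason--Stothers inequality \cite{mason}.

\begin{thm}\label{abc}
Let $P_1,P_2,P_3\in k[t]$ be pairwise coprime, with sum zero and with derivatives not all zero. Then $\max\deg P_i$ is less than the number of distinct roots of $P_1P_2P_3$.
\end{thm}

We need one case of the Russell--Sathaye criterion \cite[Theorem 2.3.1]{rs}.

\begin{thm}\label{rs}
Let $R$ be an affine domain containing $k[s]=k^{[1]}$. If $R\otimes_{k[s]}k(s)=k(s)^{[1]}$ and $s-c$ is prime in $R$ for every $c\in k$, then $R=k[s]^{[1]}$.
\end{thm}

On $\Gm$, the Grothendieck--Ogg--Shafarevich formula \cite{ray} reads as follows, with $\Sw_c\geqslant0$ the Swan conductor at $c$.

\begin{thm}\label{gos}
If $\mathcal F$ is a constructible $\Ql$-sheaf of generic rank $R$ on $\Gm$, then
$$-\chi_c(\Gm,\mathcal F)=\sum_{c\in k^*}(R-\dim\mathcal F_c)+\sum_{c\in\PP^1}\Sw_c(\mathcal F).$$
\end{thm}

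\begin{thm}\label{szp}
Let $\mathcal C\to\PP^1$ be a relatively minimal semistable fibration with a section, whose generic fibre is smooth of genus $\geqslant1$. If there are at most two singular fibres, then $\mathcal C\cong C\times\PP^1$ over $\PP^1$ for a curve $C$.
\end{thm}

In genus $\geqslant2$, Szpiro \cite{szp} proved in every characteristic that a non-isotrivial semistable fibration over $\PP^1$ has at least three singular fibres. In genus one, the Shioda--Tate formula and the bound of the Picard number by $b_2$ show that there are either none or at least four. An isotrivial semistable fibration is smooth, and it is a product because $\PP^1$ is simply connected.

Finally, the next result is a case of \cite[Corollary 3.8]{adv}; see also \cite{inv} and \cite[section 2]{gg}.

\begin{thm}\label{gupta}
Let $m\geqslant1$, $r_1,\ldots,r_m>1$, and let $e>1$ be prime to $p$. Then
$$k[X_1,\ldots,X_m,Y,Z,T]/(X_1^{r_1}\cdots X_m^{r_m}Y-Z^{p^2}-T-T^{ep})$$
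is not a polynomial ring over $k$.
\end{thm}

\section{Injective Maps of the Plane}

Most of this section is devoted to the following result.

\begin{prop}\label{der}
Let $\delta$ be a degree function on $B=k^{[2]}$ which is positive on $B\setminus k$. Let $\xi$ be a $k$-derivation of $B$ such that
\begin{enumerate}
\item[\rm(a)] the elements of $\xi(B)$ have no common factor, and $\xi^p=0$;
\item[\rm(b)] $\delta(\xi H)<\delta(H)$ for every non-zero $H\in B$.
\end{enumerate}
Then $\xi$ annihilates a coordinate of $B$.
\end{prop}

We set up the notation for its proof. Choose coordinates $X,Y$ with $\delta(X)+\delta(Y)$ minimal and $\delta(X)\leqslant\delta(Y)$. Rescale $\delta$ so that $a=\delta(X)$ and $b=\delta(Y)$ are coprime integers; its values now lie in a cyclic subgroup of $\mathbb Q$. Extend $\delta$ to $k(X,Y)$ and put $\nu=-\delta$. Then (b) holds for all non-zero rational functions. Let $\wt$ be the weighted degree with $\wt X=a$ and $\wt Y=b$, and let $H^+$ be the leading form of $H\in B$ for $\wt$.

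If the $\nu$-residue of $Y^a/X^b$ is transcendental over $k$, then $\delta=\wt$. {\it In Lemmas \ref{stop}--\ref{lead} we assume that this residue lies in $k$.} After scaling $X$, it equals $1$. The minimality of the coordinates gives $2\leqslant a<b$.

We construct a sequence of {\it levels}. Level $i$ is a pair $z_i,u_i$ generating $k(X,Y)$, with
$$0<\tau_i:=\nu(u_i)\leqslant m_i:=\nu(z_i).$$
Whenever the construction yields $\nu(u_i)>\nu(z_i)$, we replace $u_i$ by $u_i+z_i$. Put $O_i=k[z_i,u_i]_{(z_i,u_i)}$. We start with
$$z_0=X^\alpha Y^\beta\quad(\alpha a+\beta b=-1),\qquad u_0=Y^a/X^b-1.$$
Then $z_0^aX$ and $z_0^bY$ are units of $O_0$, and $m_0=1$.

Given level $i$, write $\tau_i/m_i=w_i/r_i$ in lowest terms, so that $w_i\leqslant r_i$, and put $v=u_i^{r_i}/z_i^{w_i}$. If the residue of $v$ is transcendental, then $\nu$ is monomial in $z_i,u_i$, and we stop. Otherwise the residue is some $\gamma\in k^*$, and we put
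$$z_{i+1}=z_i^\alpha u_i^\beta\quad(\alpha r_i+\beta w_i=1),\qquad u_{i+1}=v-\gamma.$$
Then $z_i=z_{i+1}^{r_i}v^{-\beta}$ and $u_i=z_{i+1}^{w_i}v^{\alpha}$. Thus $O_i\subset O_{i+1}$ and $m_{i+1}=m_i/r_i$. Define
$$c_0=ab,\quad c_{i+1}=r_i(c_i-\tau_i),\qquad\kappa_0=-a-b,\quad\kappa_{i+1}=\kappa_i+\tau_i.$$
These numbers satisfy
\begin{equation}\label{sum}
c_{i+1}+\kappa_{i+1}=c_i+\kappa_i+(r_i-1)(c_i-\tau_i).
\end{equation}
Since the monomial substitutions above are unimodular, induction gives
\begin{equation}\label{vol}
dX\wedge dY=(\text{unit of }O_i)\cdot z_i^{\kappa_i/m_i}\,\frac{dz_i}{z_i}\wedge du_i.
\end{equation}

\begin{lem}\label{stop}
The construction stops at some level $N$, and $c_i\geqslant\tau_i$ for all $i\leqslant N$.
\end{lem}

\begin{proof}
Fix a level $l$ and put $\theta=\sum_{i\leqslant l}m_i\tau_i$. We have $m_l(c_l-\tau_l)=ab-\theta$, and the terms $m_i\tau_i$ have a positive lower bound. So it is enough to show that $\theta\leqslant ab$.

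Let $M$ be a large and sufficiently divisible integer. The polynomials $H$ with $\wt H<M\theta$ form a space of dimension $M^2\theta^2/(2ab)+O(M)$. Put $h_0=z_0^{M\theta-1}H\in O_0$. For $i=0,\ldots,l$ in turn, require $h_i$ to lie in the ideal of $O_i$ generated by the monomials in $z_i,u_i$ of value at least $Mm_i\tau_i$. This imposes at most $M^2m_i\tau_i/2+O(M)$ linear conditions. For $i<l$ it allows us to write $h_i=z_{i+1}^{Mr_i\tau_i}h_{i+1}$ with $h_{i+1}\in O_{i+1}$.

If all the conditions hold, then $\nu(h_0)\geqslant M\theta$. Hence $\delta(H)<0$, and so $H=0$. Comparing dimensions gives $\theta^2/(ab)\leqslant\theta$.
\end{proof}

Write a non-zero $H\in O_i[z_i^{-1}]$ as $z_i^{-e}h$ with $h\in O_i\setminus z_iO_i$. Let $n_i(H)$ be the order of $h$ in the discrete valuation ring $O_i/z_iO_i$, and put
$$\delta_i(H)=m_ie,\qquad o_i(H)=\delta_i(H)-c_in_i(H).$$
We also put $n_{N+1}=0$ and $\delta_{N+1}=o_{N+1}=\delta$. For $H\in B$, the integer $n_0(H)$ is the multiplicity of $Y^a-X^b$ in $H^+$, and
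\begin{equation}\label{o0}
o_0(H)=\wt\bigl(H^+/(Y^a-X^b)^{n_0(H)}\bigr)\geqslant0.
\end{equation}

\begin{lem}\label{mono}
Let $i\leqslant N$ and $0\neq H\in O_i[z_i^{-1}]$. Then $n_i(H)\geqslant r_in_{i+1}(H)$, and
$$o_{i+1}(H)\geqslant o_i(H)+(c_i-\tau_i)\bigl(n_i(H)-r_in_{i+1}(H)\bigr).$$
If $n_i(H)=r_in_{i+1}(H)$, then $o_{i+1}(H)=o_i(H)$. In all cases $o_i(H)\leqslant\delta(H)$.
\end{lem}

\begin{proof}
Put $n=n_i(H)$ and $n'=n_{i+1}(H)$. Let $d$ be the least value of a monomial in the power series of $h$ in $z_i,u_i$. Then $\delta_{i+1}(H)=\delta_i(H)-d$. The monomial $u_i^n$ occurs in $h$, so $d\leqslant n\tau_i$. For $i<N$, the integer $n'$ is the multiplicity of $u_i^{r_i}-\gamma z_i^{w_i}$ in the part of $h$ of value $d$. Hence $r_in'\tau_i\leqslant d$, and this also holds for $i=N$. The first three assertions now follow from
$$o_{i+1}(H)-o_i(H)=(c_i-\tau_i)(n-r_in')+(n\tau_i-d).$$
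By Lemma \ref{stop}, we get $o_i(H)\leqslant o_{i+1}(H)\leqslant\cdots\leqslant o_{N+1}(H)=\delta(H)$.
\end{proof}

Let $\Omega_i$ be the free $O_i$-module with basis $dz_i/z_i$, $du_i$. Call a rational $1$-form $\omega$ {\it non-degenerate at level $i$} if $z_i^e\omega$ is part of a basis of $\Omega_i$ for some integer $e$. In that case put $s_i(\omega)=m_ie$.

\begin{lem}\label{form}
Let $\omega$ be non-degenerate at level $i$. Then $\delta(\omega(\xi))<s_i(\omega)$. If $i<N$, then $\omega$ is non-degenerate at level $i+1$, and $s_{i+1}(\omega)\leqslant s_i(\omega)$.
\end{lem}

\begin{proof}
By (b),
\begin{equation}\label{neg}
\delta(\xi z_i/z_i)<0\quad\text{and}\quad\delta(\xi u_i)<0.
\end{equation}
As $\delta\leqslant0$ on $O_i$, the first assertion follows.

Write $z_i^e\omega=h_1\,dz_i/z_i+h_2u_i\,du_i/u_i$, where $h_1$ or $h_2$ is a unit of $O_i$. The forms $dz_i/z_i$ and $du_i/u_i$ are a basis of $\Omega_{i+1}$. It is therefore enough to show that $(h_1,h_2u_i)O_{i+1}$ is generated by a power of $z_{i+1}$. This is clear if $h_1$ is a unit. Otherwise $h_2$ is a unit, and $h_1\in(z_i,u_i)O_{i+1}=u_iO_{i+1}$ because $w_i\leqslant r_i$. The ideal is then generated by $z_{i+1}^{w_i}$.
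\end{proof}

For a polynomial $F\in k[X]$, put
$$\omega_1=dX,\quad\omega_2=dY-F\,dX,\qquad P=\omega_1(\xi),\quad Q=\omega_2(\xi).$$
The forms $dX/X$ and $dY/Y$ are a basis of $\Omega_0$. Each of $X$, $Y$ and (if $F\neq0$) $XF$ is a unit of $O_0$ times a power of $z_0$. So $\omega_1$ and $\omega_2$ are non-degenerate at level $0$, and hence at every level.

Assume that $PQ\neq0$. By Lemma \ref{form},
$$\sigma_i:=\min\{s_i(\omega_1),s_i(\omega_2)\}>0.$$
Call level $i$ {\it balanced} if
$$n_i(P)=n_i(Q)\quad\text{and}\quad\delta_i(P)+s_i(\omega_2)=\delta_i(Q)+s_i(\omega_1).$$

\begin{lem}\label{bal}
If level $i$ is not balanced, then $\kappa_i+\sigma_i<0$.
\end{lem}

\begin{proof}
Omit the index $i$ from $z_i,u_i$, and write $\omega_j=z^{-e_j}(h_{j1}\,dz/z+h_{j2}\,du)$ with $m_ie_j=s_i(\omega_j)$. Put
$$T_1=z^{-\kappa_i/m_i-e_2}P,\qquad T_2=z^{-\kappa_i/m_i-e_1}Q.$$
By \eqref{vol} and Cramer's rule, $\xi z/z$ and $\xi u$ are, up to units of $O_i$, equal to $h_{22}T_1-h_{12}T_2$ and $h_{21}T_1-h_{11}T_2$.

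By hypothesis, the pairs $(\delta_i,-n_i)$ of $T_1$ and $T_2$ differ. Suppose that the pair of $T_1$ is lexicographically larger. One of $h_{21},h_{22}$ is a unit, so one of $\xi z/z$, $\xi u$ has the same $\delta_i$ and $n_i$ as $T_1$. Lemma \ref{mono} and \eqref{neg} now give
$$0>o_i(T_1)=\kappa_i+s_i(\omega_2)+o_i(P).$$
Since $o_i(P)\geqslant o_0(P)\geqslant0$, we are done. The other case is symmetric.
\end{proof}

\begin{lem}\label{lead}
Assume that $PQ\neq0$ and $\delta(Q)<b$. If $p=2$, assume also that $P$ and $Q$ are squares. Then $Q^+=\lambda X^eP^+$ with $\lambda\in k^*$ and $0\leqslant ea<b$. If moreover $F=0$, then $\delta(X^eP)<b$.
\end{lem}

\begin{proof}
We have $o_0(P)\leqslant\delta(P)<a$ and $o_0(Q)\leqslant\delta(Q)<b$. By \eqref{o0}, up to constant factors,
$$P^+=(Y^a-X^b)^{n_0(P)},\qquad Q^+=X^e(Y^a-X^b)^{n_0(Q)},\qquad ea<b.$$
If $n_0(P)=n_0(Q)=0$, then $P$ is constant and the lemma follows. Otherwise there is a least $i\leqslant N$ such that $n_i(H)>r_in_{i+1}(H)$ for some $H\in\{P,Q\}$. Put $\epsilon=2$ if $p=2$, and $\epsilon=1$ otherwise. Then $n_i(H)-r_in_{i+1}(H)\geqslant\epsilon$, and Lemma \ref{mono} gives
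\begin{equation}\label{big}
b>\max\{\delta(P),\delta(Q)\}\geqslant\epsilon(c_i-\tau_i).
\end{equation}

We claim that some level $l\leqslant i$ is balanced. Suppose not. Let $j\leqslant i$ be the largest index with $m_j=1$. For $l<j$ we have $r_l=\tau_l=1$. Hence $c_j,\kappa_j,\sigma_j$ are integers, and $c_j+\kappa_j=ab-a-b$. Lemma \ref{bal} gives $\kappa_j+\sigma_j\leqslant-1$, so
$$c_j-\tau_j\geqslant ab-a-b+\sigma_j.$$
If $j<i$, then $r_j\geqslant2$, and \eqref{sum} gives $c_i+\kappa_i\geqslant ab-a-b+(c_j-\tau_j)$. Here $\kappa_i<0$ by Lemma \ref{bal}, and $\tau_i\leqslant1\leqslant ab-a-b$. Thus $c_i-\tau_i\geqslant c_j-\tau_j$ whether or not $j<i$, and \eqref{big} becomes
$$b>\max\{\delta(P),\delta(Q)\}\geqslant\epsilon(ab-a-b+\sigma_j).$$
As $\sigma_j\geqslant1$, this is impossible if $a\geqslant3$, or $p=2$, or $\sigma_j\geqslant2$. There remains the case where $a=2$, $p$ is odd and $\sigma_j=1$. Here $z_j^2X$ is a unit of $O_j$, so $s_j(\omega_1)=2$ and therefore $s_j(\omega_2)=1$. By Lemma \ref{form}, $\max\{\delta(P),\delta(Q)\}<2\leqslant b-1$, which is again a contradiction. The claim is proved.

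Let $l\leqslant i$ be balanced. By the choice of $i$, we have $n_l=m_ln_0$ and $o_l=o_0$ on both $P$ and $Q$. Hence $n_0(P)=n_0(Q)$, which is the first assertion. Moreover
$$ea=o_l(Q)-o_l(P)=s_l(\omega_2)-s_l(\omega_1).$$
By Lemma \ref{form}, $\delta(X^eP)<ea+s_l(\omega_1)=s_l(\omega_2)\leqslant s_0(\omega_2)$. If $F=0$, then $s_0(\omega_2)=b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{der}]
We may assume that $P=\xi X$ and $\xi Y$ are both non-zero. We first show that $\xi Y\in k[X]P$. If $\delta=\wt$, then (b) gives $P\in k$ and $\xi Y\in k[X]$. So suppose that we are in the situation of the preceding lemmas.

If $p=2$, then $0=\xi P=P_XP+P_Y\,\xi Y$. As $P$ and $\xi Y$ are coprime, $P$ divides $P_Y$. Hence $P_Y=P_X=0$, and $P$ is a square. In the same way $\xi Y$ is a square.

Start with $F=0$, so that $Q=\xi Y$ and $\delta(Q)<b$. As long as $Q\neq0$, apply Lemma \ref{lead} and replace $F$ by $F+\lambda X^e$. This replaces $Q$ by $Q-\lambda X^eP$ and lowers $\wt Q$, so the successive exponents $e$ decrease. We check that the hypotheses of the lemma persist. In the first round $\delta(X^eP)<b$ by the lemma. In later rounds $\delta(X^eP)<(e+1)a<b$, since $e$ has decreased. If $p=2$, then $P^+$ and $Q^+$ are squares, so $e$ is even and the new $Q$ is a square. The process therefore ends with $Q=0$.

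Thus $\xi Y=FP$. By (a), $P$ is constant, so $\xi$ is a constant multiple of $\partial_X+F\partial_Y$. The equation $\xi^pY=0$ says that $F$ has no term $X^e$ with $p\mid e+1$. Hence $F=R'$ for some $R\in k[X]$, and $\xi(Y-R)=0$.
\end{proof}

In view of Lemma \ref{bij}, the next theorem is Theorem A.

\begin{thm}\label{main}
Let $B\subseteq A$ be polynomial rings in two variables over $k$, with $A^q\subseteq B$. Then there is a chain $B=B_0\subset B_1\subset\cdots\subset B_e=A$ such that, for each $i<e$ and suitable $X_i,Y_i$,
$$B_i=k[X_i,Y_i]\quad\text{and}\quad B_{i+1}=k[X_i^{1/p},Y_i].$$
\end{thm}

\begin{proof}
Let $A=k[s,t]$ and $B=k[X,Y]\neq A$. By induction on the degree of the extension, it suffices to find a coordinate of $B$ lying in $A^p$. We may assume that $B\nsubseteq A^p$.

Choose an element of $A\setminus B$ whose $p$-th power $\theta$ lies in $B$. Then $\theta\notin B^p$, so $\theta_X,\theta_Y$ are not both zero. Put
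$$\xi=\frac{\theta_Y\partial_X-\theta_X\partial_Y}{\gcd(\theta_X,\theta_Y)}.$$
The restrictions of $\partial_s$ and $\partial_t$ to $B$ annihilate $\theta$. So they equal $\rho_s\xi$ and $\rho_t\xi$ for some $\rho_s,\rho_t\in k(s,t)$. Since $A$ is finite over $B$, the elements $\xi X,\xi Y$ remain coprime in $A$, and hence $\rho_s,\rho_t\in A$. They are not both zero, as $B\nsubseteq A^p$; say $\rho_t\neq0$.

Let $\delta$ be the total degree in $s,t$. For $0\neq H\in B$ we get
$$\delta(\xi H)\leqslant\delta(\partial_tH)<\delta(H).$$
The derivation $\xi^p$ also annihilates $\theta$, so $\xi^p=h\xi$ with $h\in B$. Comparing degrees gives $\delta(h)<0$, that is, $h=0$. By Proposition \ref{der}, a coordinate of $B$ is annihilated by $\xi$, and hence by $\partial_s$ and $\partial_t$. It therefore lies in $A^p$.
\end{proof}

\begin{cor}\label{perf}
Let $\mathcal P=k[x^{1/p^\infty},y^{1/p^\infty}]$.
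\begin{enumerate}
\item[\rm(i)] $\Aut_k\mathcal P$ is generated by $\Aut_kk[x,y]$ and $(x,y)\mapsto(x^p,y)$.
\item[\rm(ii)] Every finite subgroup of $\Aut_k\mathcal P$ is conjugate to a subgroup of $\Aut_kk[x,y]$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Let $\sigma\in\Aut_k\mathcal P$. After composing with a power of $(x,y)\mapsto(x^p,y^p)$, we have $\sigma(x),\sigma(y)\in k[x,y]$. Apply Theorem \ref{main} to $k[\sigma(x),\sigma(y)]\subseteq k[x,y]$.

(ii) Form a graph whose vertices are the subrings $R=k^{[2]}$ with perfect closure $\mathcal P$, where $R$ is identified with $R^p$. Its edges are the inclusions of degree $p$. The graph is connected by Theorem \ref{main}.

A path without backtracking gives fraction fields $K_0\supset K_1\supset\cdots$ with $K_{i+1}\neq K_{i-1}^p$. We have $K_1\nsubseteq K_0^p$. If $K_i\nsubseteq K_0^p$, then $K_i\cap K_0^p=K_{i-1}^p$ by degrees, so $K_{i+1}\nsubseteq K_0^p$. Hence the path never closes, and the graph is a tree.

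A finite group therefore fixes a vertex or an edge. The relative degree $[\Frac R:\Frac\sigma R]\in p^{\mathbb Z}$ is multiplicative in $\sigma$, so it equals $1$ if $\sigma$ has finite order. Such a $\sigma$ cannot invert an edge, and it preserves $R$ if it fixes the vertex of $R$. Thus the group preserves some $R$, which is the image of $k[x,y]$ under an automorphism of $\mathcal P$.
\end{proof}

\section{Acyclic Plane Curves}

We begin with two lemmas on pencils. Let $\varphi\in k(x,y)\setminus k$ be such that $k(\varphi)$ is algebraically closed in $k(x,y)$. Write $\varphi=G_0/G_\infty$ with coprime polynomials, and put $G_\beta=G_0-\beta G_\infty$ for $\beta\in k$. We call the $G_\beta$, $\beta\in\PP^1$, the {\it members} of the pencil, and regard them up to constant factors.

The ratio of two members generates $k(\varphi)$, so it is not a proper power in $k(x,y)$. Hence, if two members have the form $U^a$ and $V^b$, then $\gcd(a,b)=1$. Also $d\varphi\neq0$, so Theorem \ref{abc} applies to any three members restricted to a general line.

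\begin{lem}\label{three}
At most two members are powers with an exponent which is greater than $1$ and prime to $p$.
\end{lem}

\begin{proof}
Suppose that there are three, with exponents $a,b,c$. Theorem \ref{abc} gives $1/a+1/b+1/c>1$. As the exponents are pairwise coprime, they are $2,3,5$, and $p>5$. Consider the icosahedral Galois cover of the $\varphi$-line, branched with these indices over the three points. Its pull-back to $\A^2$ is connected, since $k(\varphi)$ is algebraically closed in $k(x,y)$. After normalisation it is \'etale, by Abhyankar's lemma and purity. But $\A^2$ has no non-trivial connected \'etale Galois cover of degree prime to $p$.
\end{proof}

\begin{lem}\label{count}
Suppose that the pencil has no base point in $\A^2$. Then it cannot have three members $U^a,V^b,f^j$ with all the following properties: $a,b>1$ are prime to $p$, the curve $f=0$ is irreducible and acyclic, and $f,\varphi$ are algebraically independent.
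\end{lem}

\begin{proof}
We may assume that $f$ is irreducible and $U^a-V^b=f^j$. Put $d=\deg f$ and $D=\max\{a\deg U,b\deg V\}$. Theorem \ref{abc} gives
\begin{equation}\label{mas}
D<D/a+D/b+d.
\end{equation}

The polynomials $U,V$ are algebraically independent. They have no zero on $f=0$, so they take constant values $\lambda,\mu\in k^*$ there. Since $p\nmid a$, the elements $f^j$ and $V-\mu$ are regular parameters of $k[U,V]$ at $(\lambda,\mu)$. In this local ring, the monomials $f^{j\alpha}(V-\mu)^\gamma$ with $j\alpha+\gamma\geqslant M$ generate an ideal of colength $M^2/(2j)+O(M)$. An element of $k[U,V]$ lying in this ideal is divisible by $f^M$ in $k[x,y]$, so it is zero if its degree is less than $Md$.

On the other hand, the products $f^{j\alpha}U^\beta V^\gamma$ with $0\leqslant\beta<a$ are linearly independent, and have degree at most $jd\alpha+D\gamma/b+D$. At least $abdM^2/(2jD)-O(M)$ of them have degree less than $Md$. Letting $M$ grow, we obtain $d\leqslant D/(ab)$. Now \eqref{mas} gives $ab<a+b+1$, which is false for coprime $a,b>1$.
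\end{proof}

From now on $L\subset\A^2$ is an acyclic curve with reduced equation $f=f_1\cdots f_\rho$ and irreducible components $L_i=\{f_i=0\}$. Since $L$ is connected and $f$ is reduced, $f$ is not a polynomial of degree $>1$ in another polynomial. So $k(f)$ is algebraically closed in $k(x,y)$, and the generic fibre of $f$ is geometrically integral.

\begin{lem}\label{tame}
For $c\in k^*$ the polynomial $f-c$ is irreducible. The sheaf $\mathcal F=R^1f_!\Ql$ is lisse on $\Gm$ and tamely ramified at $0$ and $\infty$.
\end{lem}

\begin{proof}
Since $R^0f_!\Ql=0$, we have $H^0_c(\A^1,\mathcal F)=H^1_c(\A^2,\Ql)=0$. So each stalk of $\mathcal F$ injects into the generic stalk. Let $R$ be the generic rank, and $\rho_c$ the number of components of $f=c$. As $\chi_c(L)=1$, Theorem \ref{gos} gives
$$0=\chi_c(\A^2\setminus L)=\sum_{c\in k^*}(\rho_c-1)+\sum_{c\in k^*}(R-\dim\mathcal F_c)+\sum_{c\in\PP^1}\Sw_c(\mathcal F).$$
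All terms are non-negative, so all vanish. Finally, $f-c$ is not a proper power, because $k(f)$ is algebraically closed in $k(x,y)$.
\end{proof}

Choose $q$ so that, over $k(f^{1/q})$, the normalised generic fibre of $f$ is the complement of an \'etale divisor in a smooth projective curve $C_\eta$. Let $g$ be the genus of $C_\eta$ and $r\geqslant1$ the degree of the divisor. The generic stalk of $\mathcal F$ has dimension $2g+r-1$. It is an extension of $H^1(C_{\bar\eta},\Ql)$ by the reduced permutation representation on the $r$ points at infinity.

By Lemma \ref{tame}, there is an integer $n$ prime to $p$ with the following property. Over $k(s)$, where $s^{nq}=f$, the $r$ points are rational, and $H^1(C_{\bar\eta},\Ql)$ is unramified on $\Gm$ with unipotent inertia at $0$ and $\infty$. If $(g,r)=(0,1)$, we take $n=1$.

Let $W$ be the normalisation of $\A^2$ in $k(x,y)(s)$. The group $\mu_n$ acts on $W$ through multiplication on $s$. All fibres of $f$ are reduced, so all fibres $W_c$ of $s:W\to\A^1$ are generically smooth. For $c\neq0$, the fibre $W_c$ is universally homeomorphic to the curve $f=c^{nq}$. Over each $L_i$ lies a single curve $L_i'$. It is fixed pointwise by $\mu_n$, and $s$ has order $1$ along it.

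\begin{prop}\label{prod}
There are a smooth projective curve $C$ of genus $g$ over $k$, a set $S\subset C$ of $r$ points, and an isomorphism over $\Gm$
$$W\setminus W_0\cong(C\setminus S)\times\Gm.$$
\end{prop}

\begin{proof}
Take a resolution $\mathcal V$ of a normal projective completion of $W$, on which $s$ is a morphism to $\PP^1$. Let $\Delta\subset\mathcal V$ be the preimage of the boundary. It is connected because $W$ is affine, and its horizontal components are $r$ sections.

If $g\geqslant1$, the relatively minimal model $\mathcal C$ of $\mathcal V\to\PP^1$ is semistable, by Grothendieck's criterion and \cite[Theorem 2.4]{dm}. Its Jacobian has good reduction over $\Gm$. Hence, for any $g\geqslant0$ and $c\in k^*$, the fibre $\mathcal V_c$ is a tree of smooth curves whose genera add up to $g$.

Let $E$ be the component of $\mathcal V_c$ over $W_c$. It has multiplicity one. Since the fibres of the resolution are connected and $\mathcal V_c$ is a tree, $E\setminus\Delta\to W_c$ is bijective. Let $E\cap\Delta$ consist of $r'$ points. These lie in distinct connected components of $\Delta\cap\mathcal V_c$. Each such component meets one of the sections, since $\Delta$ is connected. Thus $r'\leqslant r$. Lemma \ref{tame} gives
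$$2g(E)+r'-1=2g+r-1,$$
so $g(E)=g$ and $r'=r$.

If $g\geqslant1$, it follows that $\mathcal C_c=E$. If $g=0$, any component of multiplicity one can be retained when contracting to a $\PP^1$-bundle, so we choose such a bundle $\mathcal C$ with $\mathcal C_c=E$ for all $c\in k^*$. In both cases $\mathcal C$ is smooth over $\Gm$. The $r$ sections are disjoint there, because they pass through the $r$ distinct points of $E\cap\Delta$.

If $g\geqslant1$, then $\mathcal C=C\times\PP^1$ by Theorem \ref{szp}, and the sections are constant. If $g=0$, trivialise $\mathcal C$ over $\Gm$ so that the first $\min\{r,3\}$ sections are among $\infty,0,1$. Any further section is a function $u$ for which $u$ and $1-u$ are units on $\Gm$, so it is constant too.

Finally, $W\setminus W_0$ and $(C\setminus S)\times\Gm$ are normal affine surfaces with the same function field and the same prime divisors. Hence they coincide.
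\end{proof}

By Lemma \ref{bij}, injective maps preserve acyclicity in both directions, and the curves listed in Theorem B are acyclic. So Theorem B follows from Theorem A and the next result.

\begin{thm}\label{lz}
There is an injective morphism $\Phi:\A^2\to\A^2$ such that $\Phi(L)$ is of type {\rm(i)} or {\rm(ii)} in Theorem B.
\end{thm}

\begin{proof}
Suppose first that $(g,r)=(0,1)$. The $f_i$ are units on the generic fibre of $f$, so they lie in $k(f)$, and $\rho=1$. Thus all fibres of $W\to\A^1$ are irreducible and generically reduced, hence integral since $W$ is normal. By Theorem \ref{rs}, $k[W]=k[s,t]$. Then $k[t^q,f]\subseteq k[x,y]\subseteq k[s,t]$, and we take $\Phi=(t^q,f)$.

Now let $(g,r)\neq(0,1)$. We arrange that $\mu_n$ preserves the subfield $k(C)$ of $k(W)=k(C)(s)$. If $g\geqslant1$ or $r\geqslant3$, this is automatic, since all morphisms $\Gm\to C\setminus S$ are constant. If $(g,r)=(0,2)$, let $\psi$ be a coordinate on $C\setminus S=\Gm$. Multiplying $\psi$ by a power of $s$, we change the product decomposition so that
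\begin{equation}\label{psi}
\psi\text{ has order zero along }L_1'.
\end{equation}
An element of $\mu_n$ sends $\psi$ to $\lambda s^i\psi^{\pm1}$, and \eqref{psi} forces $i=0$.

The $q$-th power of a $\mu_n$-invariant function lies in $k(x,y)$. So, by L\"uroth's theorem, $k(C)\cap k(x,y)=k(\varphi)$ for a non-constant $\varphi$. This field is algebraically closed in $k(x,y)$, and $f,\varphi$ are algebraically independent. The map $C\to\PP^1$ given by $\varphi$ is the quotient by $\mu_n$ followed by a purely inseparable map. By its {\it branch points} and their {\it indices} we mean those of the quotient map. Let $\overline S\subset\PP^1$ be the image of $S$, and let $G_\beta$ be the members of the pencil of $\varphi$. We record four facts.

\begin{enumerate}
\item[(1)] On $\A^2\setminus L$, the function $\varphi$ is a morphism onto $\PP^1\setminus\overline S$ with irreducible fibres, by Proposition \ref{prod}. In particular, for $\beta\in\overline S$ the member $G_\beta$ is a monomial in the $f_i$.

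\item[(2)] If $\beta\notin\overline S$ is a branch point of index $e$, then $e$ divides the multiplicity of this fibre. Indeed, outside $L$ the ramification indices of $W\to\A^2$ are powers of $p$.

\item[(3)] $|\overline S|\geqslant\rho$. Indeed, each $f_i$ is a power of $s$ times a unit of $C\setminus S$. The divisors of these units are $\mu_n$-invariant, of degree zero and supported on $S$, and they span a group of rank at least $\rho-1$.

\item[(4)] Up to equivalence, only one valuation of $k(x,y)$ is trivial on $k(\varphi)$ and positive on $f$, since any extension of it to $k(C)(s)$ is $s$-adic. Every base point of the pencil in $\A^2$ is the centre of such a valuation, and so is every $L_i$ on which $\varphi$ is non-constant.
\end{enumerate}
By (4), there are three cases.

\medskip\noindent
{\it Case} 1: There is no base point, and $\varphi$ is non-constant on exactly one component, which we renumber as $L_1$.

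Since $L_1'$ dominates $C$ and is fixed pointwise, $\mu_n$ acts trivially on $C$. So $k(x,y)$ is purely inseparable over $k(\varphi,f)$. The members $G_\beta$ with $\beta\in\overline S$ are pairwise coprime monomials in $f_2,\ldots,f_\rho$, and at most one of them is constant. By (3), one is constant and the others are powers of $f_2,\ldots,f_\rho$ respectively. We may therefore assume that $\varphi\in k[x,y]$ and that $L_i=\{\varphi=\beta_i\}$ for $i\geqslant2$. These $f_i$ lie in $k(\varphi)$, so $k(\varphi,f)=k(\varphi,f_1)$.

Every fibre of $\varphi$ is irreducible and meets $L_1$, so $f_1$ is not constant on it. By Lemma \ref{bij}, $\Phi=(\varphi,f_1)$ is injective, and $\Phi(L)$ is of type (i).

\medskip\noindent
{\it Case} 2: There is exactly one base point $O$, and $\varphi$ is constant on each $L_i$.

No member is constant, since all vanish at $O$. By (1) and (3), the members over $\overline S$ are powers of $f_1,\ldots,f_\rho$ respectively. Hence every member has the form $G_\beta=H_\beta^{e_\beta}$ with $H_\beta$ irreducible. By Lemma \ref{three}, we can choose two members outside which every $e_\beta$ is a power of $p$. Write them as $U^a$ and $V^b$, where $a,b$ are the prime-to-$p$ parts of their exponents. Then $\gcd(a,b)=1$, and every $H_\beta$ is purely inseparable over $k(U,V)$.

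Let $n_0$ be the order of the kernel of $\mu_n\to\Aut(C)$. By Hilbert's Theorem 90, the field $k(C)(s)^{\mu_n}$ equals $k(C)^{\mu_n}(us^{n_0})$ for some $u\in k(C)^*$. Put $T=(us^{n_0})^q\in k(x,y)$. Then $k(x,y)$ is purely inseparable over $k(\varphi,T)$. The zeros and poles of $T$ lie on members of the pencil, so $T$ is a Laurent monomial in the $H_\beta$. Hence $k(x,y)$ is purely inseparable over $k(U,V)$.

A curve contracted by $\Phi=(U,V)$ would be one of the curves $H_\beta=0$. But each of these contains $O$, and $\Phi^{-1}(0,0)=\{O\}$. So $\Phi$ is injective by Lemma \ref{bij}, and $\Phi(L)$ is of type (ii).

\medskip\noindent
{\it Case} 3: There is no base point, and $\varphi$ is constant on each $L_i$.

We show that this case does not occur. Since $L$ is connected, $\varphi(L)$ is a single point $\beta_0$.

Suppose that $\overline S$ contains another point $\beta_1$. Then $G_{\beta_1}$ is constant, so no other member is a constant or a proper power. By (1) and (2), both $\overline S$ and the set of branch points lie in $\{\beta_0,\beta_1\}$. Hence $C=\PP^1$, with a single point over each of $\beta_0,\beta_1$. It follows that $(g,r)=(0,2)$ and $\beta_0\in\overline S$, which contradicts \eqref{psi}.

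Thus $\overline S=\{\beta_0\}$. By (1) and (3), $\rho=1$ and $G_{\beta_0}=f^j$ with $j\geqslant1$. The image of $L_1'$ in $C$ is a $\mu_n$-fixed point over $\beta_0$, so $r=1$ and therefore $g\geqslant1$. A tame cyclic cover of $\PP^1$ of positive genus has at least three branch points. By (2), two branch points other than $\beta_0$ give members $U^a$ and $V^b$ with $a,b>1$ prime to $p$. This contradicts Lemma \ref{count}.
\end{proof}

\begin{cor}
For every injective morphism $\iota:\A^1\to\A^2$ there are a composite $\Phi$ of automorphisms and copies of $\Fr$, and a coordinate $t$ on $\A^1$, such that $\Phi\iota(t)=(t^{bq},t^{aq})$ for some $q$ and some coprime $a,b\geqslant1$ not divisible by $p$.
\end{cor}

\begin{proof}
The image of $\iota$ is irreducible and acyclic. By Theorem B, some $\Phi$ maps it onto $x^a=y^b$; a coordinate line is covered by $a=b=1$. The lift of $\Phi\iota$ to the normalisation of this curve is an injective polynomial in one variable, hence a $q$-th power of a linear one.
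\end{proof}

\section{Generalised Asanuma Varieties}

The proof of Theorem \ref{main} finds a polynomial ring between the two given ones. In higher dimensions, the only candidate can be a generalised Asanuma variety. The following is Theorem C.

\begin{thm}\label{high}
For each $n\geqslant3$ there is a finite purely inseparable extension $B\subset A$ of degree $p^2$, with both rings isomorphic to $k^{[n]}$, such that no ring strictly between them is isomorphic to $k^{[n]}$.
\end{thm}

\begin{proof}
Put $m=n-2$, fix $e>1$ prime to $p$, and let
$$A=k[x_1,\ldots,x_m,\eta,v]=k^{[n]},\qquad M=x_1\cdots x_m,\qquad\tau=M\eta-v^p.$$
The elements $y=\eta^p$, $z=v-\tau^e$ and $t=\tau^p$ satisfy
$$M^py=z^{p^2}+t+t^{ep}.$$
Since $z^p+t^e=v^p$, the ring $D=k[x_1,\ldots,x_m,y,z,t]$ contains
$$R=k[x_1,\ldots,x_m,\eta^p,v^p]=k^{[n]}.$$
So $D$ has dimension $n$, and it is the coordinate ring of the smooth hypersurface displayed above. By Theorem \ref{gupta}, $D\neq k^{[n]}$.

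The ring $D$ has a derivation $\partial$ with $\partial z=1$ which annihilates $x_1,\ldots,x_m,y,t$, and hence $R$. As $D=R[z]$ and $z^p\in R$, each of the extensions $R\subset D\subset A$ has degree $p$.

Let $\sigma$ be the automorphism of $D$ which fixes $x_1,\ldots,x_m,z$ and satisfies
$$\sigma(t)=t+M^pz,\qquad\sigma(y)=y+z+\frac{(t+M^pz)^{ep}-t^{ep}}{M^p}.$$
Put $B=\sigma^{-1}(R)=k^{[n]}$ and $K=\Frac B$. Then $A^{p^2}\subseteq D^p\subseteq B$. Since $\partial\sigma(y)=1$, we have $y\notin K$. Hence $\Frac A=K(\eta)$ is a simple purely inseparable extension of degree $p^2$, and its only proper intermediate field is $K(y)=\Frac D$. Consequently $D$ is the only normal ring strictly between $B$ and $A$, and it is not a polynomial ring.
\end{proof}

\end{document}
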